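\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{counterexample}[thm]{Counterexample}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\IG}{\operatorname{IG}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\CH}{\operatorname{CH}}

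\title[K-unstable Fano manifolds far from ruled]
{K-unstable Fano manifolds of Picard number one which are far from ruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K-instability of a Fano manifold of Picard number one does not force
it to be close to a ruled variety. For a prime $p$ and any $n\geq(6p)^8$, we construct
a Fano $n$-fold $X$ of Picard number one with stability threshold less than $6p\,n^{-1/8}$,
such that every generically finite dominant rational map between $X$ and a ruled variety,
in either direction, has degree at least $p$. These manifolds are not stably rational.
In particular, the conjecture of Cheltsov, Park, Prokhorov and Zaidenberg on cylinders and
K-polystability fails for Fano manifolds of Picard number one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Fano manifold of Picard number one. The K-stability of $X$ is closely
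related to its birational geometry. Odaka and Okada \cite{OO} deduced slope stability from
birational superrigidity under an additional hypothesis, and Stibitz and Zhuang \cite{SZ}
deduced K-stability from superrigidity and a bound on the $\alpha$-invariant.
Odaka and Okada also conjectured that $X$ is always K-semistable. This was disproved by
Fujita \cite{Fuj17}, and the non-homogeneous horospherical manifolds of Pasquier \cite{Pas}
are further counterexamples, see \cite{Del, HKP}. All of these counterexamples are rational
and have non-reductive automorphism groups.

One may therefore ask whether instability forces $X$ to be special from the birational
point of view. The following conjecture is a precise form of this expectation.
A \emph{cylinder} in $X$ is an open subset of the form $\mathbb{A}^1\times T$. It is
\emph{anticanonical polar} if its complement is the support of an effective
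$\Q$-divisor which is $\Q$-linearly equivalent to $-K_X$.

\begin{conjecture}[{Cheltsov--Park--Prokhorov--Zaidenberg \cite{CPPZ}}]\label{conj}
A klt Fano variety without anticanonical polar cylinders is K-polystable.
\end{conjecture}

Kim, Kim and Won \cite{KKW} found singular del Pezzo surfaces which violate
Conjecture \ref{conj}; see \cite{DKKW} for a recent account of the subject.
These surfaces are rational, so they do contain cylinders. They leave open the case of
Fano manifolds of Picard number one, even in the much weaker form which asks whether
a K-unstable one is ruled. We answer this in the negative.

\begin{counterexample}[=Corollary \ref{252}]
There is a K-unstable Fano manifold of Picard number one and dimension $252$ which is
neither ruled nor stably rational. In particular, it contains no cylinder.
\end{counterexample}

Our main result says that no quantitative version survives either. Recall that $X$ is
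K-unstable exactly when its stability threshold $\delta(X)$ is less than $1$.

\begin{thm}[=Theorem \ref{main}]\label{main_intro}
Let $p$ be a prime and let $n\geq(6p)^8$. There is a Fano $n$-fold $X$ of Picard number one
with the following properties.
\begin{enumerate}
\item
We have $\delta(X)<6p\,n^{-1/8}$, and $X$ is not slope semistable along some smooth subvariety.
\item
Every generically finite dominant rational map from a ruled variety to $X$ has degree
divisible by $p$.
\item
Every generically finite dominant rational map from $X$ to a ruled variety has degree
at least $p$.
\item
$X$ is not stably rational.
\end{enumerate}
\end{thm}

Thus the stability threshold can tend to zero while the degree of irrationality tends to
infinity. Nor can one weaken ruledness to the existence of a conic bundle,
a del Pezzo fibration, or any other Mori fibration of bounded relative dimension.

\begin{corollary}[=Corollary \ref{mori}]
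For any $f\in\Z_{>0}$ and $\varepsilon>0$, and in every sufficiently large dimension, there is a
Fano manifold $X$ of Picard number one with $\delta(X)<\varepsilon$ which is not birational to
any Mori fiber space of relative dimension at most $f$.
\end{corollary}

Our manifolds are cyclic covers of linear sections of odd symplectic Grassmannians.
We detect instability by integrating a volume function on a blowing up, as in
\cite{Fuj15, Fuj19}. For the Grassmannians themselves the value of this integral is known:
Hwang, Kim and Park \cite{HKP} computed their greatest Ricci lower bounds and observed that
these can be arbitrarily small. The birational statements come from Koll\'ar's differential
forms in characteristic $p$ \cite{Kol95, Kol96}, together with the later work of
Totaro \cite{Tot}, Colliot-Th\'el\`ene--Pirutka \cite{CTP1, CTP2}, Okada \cite{Oka} and
Chen--Stapleton \cite{CS}.

The two methods impose opposite conditions. If the base has Fano index $\iota$, then
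Koll\'ar's method needs a cover of index below $\iota/p$, whereas lowering the index
makes the cover more stable. What we show is that for these bases instability persists
down to an index of order at most $\iota^{3/4}$, so that both conditions can be met for every $p$.

\bigskip

\noindent\textbf{Notation and terminology.}
Varieties are defined over $\C$ unless another base is specified.
A \emph{Fano manifold} is a smooth projective variety with ample anticanonical class.
We write $\rho_X$ for the Picard number of $X$. A variety is \emph{ruled} if it is birational
to $\pr^1\times T$ for some variety $T$. A \emph{uniruling} of $X$ is a generically finite
dominant rational map $\pr^1\times T\dashrightarrow X$, and $X$ is \emph{separably uniruled} if it
has a separable uniruling. Mori fiber spaces are assumed to have terminal singularities.
We often use the same letter for a divisor class and its pullback.

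\section{Stability thresholds and slope stability}

We collect the criteria for instability that we need.

\begin{definition}
Let $X$ be a Fano manifold, let $\sigma\colon\hat X\to X$ be a birational morphism from a smooth
projective variety and let $E\subset\hat X$ be a prime divisor. We set
\[
A_X(E):=1+\operatorname{ord}_E(K_{\hat X/X}),\qquad
S_X(E):=\frac{1}{\vol(-K_X)}\int_0^\infty\vol(\sigma^*(-K_X)-xE)\,dx.
\]
The \emph{stability threshold} $\delta(X)$ is the infimum of $A_X(E)/S_X(E)$ over all such $E$.
\end{definition}

\begin{thm}[{\cite{Fuj19, Li, FO, BJ}}]\label{valuative}
A Fano manifold $X$ is K-semistable if and only if $\delta(X)\geq1$.
\end{thm}

Slope semistability in the sense of Ross and Thomas \cite{RT} is a weaker condition than
K-semistability. Along a smooth subvariety it can be tested as follows.

\begin{proposition}[{\cite[Proposition 3.2]{Fuj15}}]\label{slope}
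Let $X$ be a Fano manifold and let $\sigma\colon\hat X\to X$ be the blowing up of a smooth
subvariety $Z$ of codimension $q\geq2$, with exceptional divisor $E$. Let $\epsilon$ be the largest
number such that $\sigma^*(-K_X)-\epsilon E$ is nef. Then $(X,-K_X)$ is slope semistable along $Z$
if and only if
\[
q\vol(-K_X)+(\epsilon-q)\vol(\sigma^*(-K_X)-\epsilon E)
-\int_0^\epsilon\vol(\sigma^*(-K_X)-xE)\,dx\geq0.
\]
\end{proposition}

\begin{remark}\label{notbig}
If $\sigma^*(-K_X)-\epsilon E$ is not big, then the left hand side above equals
$\vol(-K_X)\bigl(A_X(E)-S_X(E)\bigr)$.
\end{remark}

\section{Odd symplectic Grassmannians and their covers}

\subsection{The volume function}

The geometry in this subsection is well known, see \cite{Mih, Pas}. We include the proofs
since we also need the varieties over $\Z$.

\begin{notation}\label{B}
Fix integers $k\geq2$ and $b\geq1$, and put
\[
l:=k+b-1,\qquad \iota:=k+2b.
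\]
Let $\bar V=\Z^{2l}$ carry the standard symplectic form, and extend it to an alternating form
$\omega$ on $V:=\Z e\oplus\bar V$ with kernel $\Z e$. Let $\sU$ be the tautological subbundle on
$\Gr(k,V)$ and let $H$ be the Pl\"ucker class. We write $B_\Z\subset\Gr(k,V)$ for the zero scheme of
$\omega\in H^0(\bigwedge^2\sU^\vee)$, and $B$ for its complex fiber. Let
\[
Z:=\{U\in B\mid e\in U\}\simeq\IG(k-1,\bar V_\C),
\]
where $\IG$ denotes the Grassmannian of isotropic subspaces. Let $\sigma\colon\hat B\to B$ be the
blowing up of $Z$, with exceptional divisor $E$.
\end{notation}

\begin{lemma}\label{geometry}
\begin{enumerate}
\item
The scheme $B_\Z$ is smooth over $\Z$. Its geometric fibers are connected, of dimension
$\binom{\iota}{2}-\binom{2b}{2}$, and have anticanonical class $\iota H$.
\item
We have $\rho_B=1$. The subvariety $Z$ has codimension $2b$ and dimension at least $k+1$.
\item
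There is a $\pr^k$-bundle $\hat B\to G:=\IG(k,\bar V_\C)$, and $H-E$ is the pullback of the
Pl\"ucker class of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be an isotropic $k$-plane over any field. The image $U'$ of the map $V\to U^\vee$ induced
by $\omega$ has codimension at most one. The differential at $U$ of the section $\omega$ has image
$U^\vee\wedge U'=\bigwedge^2U^\vee$. Hence $B_\Z$ is smooth over $\Z$ of relative dimension
\[
k(2l+1-k)-\binom k2=\binom\iota2-\binom{2b}2.
\]
By adjunction, the anticanonical class is $\bigl(2l+1-(k-1)\bigr)H=\iota H$. Similarly,
\[
\dim Z=(k-1)(2l+1-k)-\binom{k-1}{2}=\dim B-2b.
\]
Since $l\geq k$, this is at least $(k-1)(k+4)/2\geq k+1$.

Let $B'$ be the variety of flags $U\subset W\subset V_\C$ such that $\dim U=k$ and $W$ is an
isotropic $(k+1)$-plane containing $e$. The map $(U,W)\mapsto W/\C e$ is a $\pr^k$-bundle over $G$,
and $B'\to B$ is surjective. So $B$ is connected. As $B_\Z$ is smooth and proper over $\Z$,
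all of its geometric fibers are connected.

The subvariety $Z$ is the zero scheme of the section of $V_\C/\sU$ given by $e$. Hence $\hat B$ is the
closure of the graph of this section in the bundle of lines in $V_\C/\sU$. This closure is $B'$,
and $\sO(E)\simeq\sW/\sU$, where $\sW$ is the tautological bundle of rank $k+1$.
Thus $\sO(H-E)\simeq\det\sW^\vee$, which proves (3). Finally $\rho_{\hat B}=\rho_G+1=2$, so $\rho_B=1$.
\end{proof}

In particular, $H-tE$ is nef for $0\leq t\leq1$. We put
\[
s(k,b):=\int_0^1\frac{\vol_{\hat B}(H-tE)}{\vol_B(H)}\,dt.
\]

\begin{proposition}[cf.\ \cite{HKP}]\label{volume}
We have
\[
s(k,b)=\frac{\int_0^1t^{2b}(1-t^2)^{k-1}dt}{\int_0^1t^{2b-1}(1-t^2)^{k-1}dt}
\geq\frac{b}{\sqrt{(b+1)(k+b)}},
\qquad
s(k,1)>\frac12\sqrt{\frac{\pi}{k+1}}.
\]
\end{proposition}

\begin{proof}
Put $d:=\dim B$ and $v(t):=\bigl((H-tE)^d\bigr)$. By Lemma \ref{geometry} (3) we have $v(1)=0$.
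Moreover,
\[
v'(t)=-d\,\bigl((H-tE)|_E^{\,d-1}\bigr).
\]
The divisor $E$ is the variety of isotropic flags $U/\C e\subset W/\C e$ of dimensions $k-1$ and $k$
in $\bar V_\C$, which is homogeneous under $\mathrm{Sp}_{2l}$. The classes $H|_E$ and $(H-E)|_E$
correspond to the fundamental weights $\varpi_{k-1}$ and $\varpi_k$. In the standard basis
$\varepsilon_1,\dots,\varepsilon_l$ of the weight lattice, $(H-tE)|_E$ therefore corresponds to
\[
\lambda_t=\varepsilon_1+\dots+\varepsilon_{k-1}+t\varepsilon_k.
\]
By the Borel--Weil theorem and the leading term of Weyl's dimension formula, for $0<t<1$ the degree
of this class is a positive constant times the product of the numbers $(\lambda_t,\alpha)$, taken
over the positive roots $\alpha$ for which they are nonzero. Only the roots involving
$\varepsilon_k$ give factors depending on $t$. The roots $\varepsilon_i\pm\varepsilon_k$ with $i<k$
give $(1-t^2)^{k-1}$, the roots $\varepsilon_k\pm\varepsilon_j$ with $j>k$ give $t^{2b-2}$, and
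$2\varepsilon_k$ gives $2t$. Hence the probability measure $-v'(t)\,dt/v(0)$ on $[0,1]$ is
proportional to $t^{2b-1}(1-t^2)^{k-1}dt$.

Let $\mu_j$ be the $j$-th moment of this measure. Integration by parts gives $s(k,b)=\mu_1$,
which is the first formula. The substitution $u=t^2$ gives
\[
\mu_2=\frac{b}{k+b},\qquad \mu_4=\frac{b(b+1)}{(k+b)(k+b+1)}.
\]
By H\"older's inequality,
\[
\mu_1^2\geq\frac{\mu_2^3}{\mu_4}\geq\frac{b^2}{(b+1)(k+b)}.
\]

If $b=1$, then $v(t)=v(0)(1-t^2)^k$. Hence $s(k,1)=I_{2k+1}$, where
$I_j:=\int_0^{\pi/2}\cos^j\theta\,d\theta$. The last inequality follows from
$I_{2k+1}^2>I_{2k+1}I_{2k+2}=\pi/(4k+4)$.
\end{proof}

\subsection{Cyclic covers}

\begin{notation}\label{X}
In addition to Notation \ref{B}, fix a prime $p$ and integers $0\leq c<k$ and $m\geq1$. We put
\[
n:=\binom\iota2-\binom{2b}2-c,\qquad r:=\iota-c-(p-1)m,\qquad a:=pm-(\iota-c),
\]
and we assume that $r\geq1$ and $a\geq1$. Let $h_1,\dots,h_c$ be linear forms and let $g$ be a form
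of degree $pm$ in the Pl\"ucker coordinates. We assume that they are \emph{very general}, by which
we mean that their coefficients are algebraically independent over $\Q$. Let
\[
Y:=B\cap\{h_1=\dots=h_c=0\},
\]
and let $\varphi\colon X\to Y$ be the cyclic cover $y^p=g$, where $y$ is the fiber coordinate of
$\sO_Y(mH)$. We put $Z_X:=\varphi^{-1}(Z\cap Y)$.
\end{notation}

\begin{proposition}\label{unstable}
The variety $X$ is a Fano $n$-fold with $-K_X\sim rH$ and $\rho_X=1$, and $Z_X$ is a smooth
subvariety of codimension $2b$. We have
\[
\delta(X)\leq\frac{2b}{r\,s(k,b)}.
\]
If the right hand side is less than $1$, then $X$ is not slope semistable along $Z_X$.
\end{proposition}

\begin{proof}
By Lemma \ref{geometry} (2), we have $\dim(Z\cap Y)\geq2$ and $n\geq4$. By Bertini's theorem, $Y$ and
$Z\cap Y$ are smooth and connected, $Y$ is transversal to $Z$, and $g$ cuts out smooth divisors on both
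$Y$ and $Z\cap Y$. Hence $X$ and $Z_X$ are smooth. They are connected because the covers are totally
ramified along nonempty divisors. Adjunction and the ramification formula give $-K_X\sim rH$.
The ramification divisor is ample on $X$ and isomorphic to the branch divisor $D\subset Y$.
The Lefschetz hyperplane theorem gives $b_2(X)=b_2(D)=b_2(Y)=b_2(B)=1$, so $\rho_X=1$.

By transversality, $\hat Y:=\sigma^{-1}(Y)$ is the blowing up of $Y$ along $Z\cap Y$, and its class in
$\hat B$ is $H^c$. Since $\varphi$ is flat, $\hat X:=X\times_Y\hat Y$ is the blowing up of $X$ along
$Z_X$, and its exceptional divisor $E_X$ is the pullback of $E$. For $0\leq t\leq1$ the classes $H$ and
$H-tE$ are nef and their difference is effective. Hence
\[
\vol_{\hat X}(H-tE_X)=p\bigl(H^c\cdot(H-tE)^n\bigr)\geq p\vol_{\hat B}(H-tE),
\]
with equality for $t=0$. It follows that $S_X(E_X)\geq r\,s(k,b)$. Since $A_X(E_X)=2b$, we obtain the
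bound on $\delta(X)$.

The nef class $H-E_X$ is pulled back from $G$, and $\dim G=\dim B-k<n$. So it is not big.
Then $H-tE_X$ is not nef for $t>1$, since otherwise $H-E_X$ would be a positive combination of a big
class and a nef class. Thus the number $\epsilon$ in Proposition \ref{slope} equals $r$, and the last
assertion follows from Remark \ref{notbig}.
\end{proof}

\section{Reduction modulo $p$}

In this section we keep Notation \ref{X} and put $\Bbbk:=\overline{\F}_p$.

\subsection{Differential forms on the special fiber}

We use the following two results.

\begin{thm}[{\cite{Kol95}, \cite[Section V.5]{Kol96}, \cite{CTP2}, \cite{Oka}}]\label{forms}
Let $Y_0$ be a smooth projective variety over $\Bbbk$ of dimension $n\geq3$ and let $L$ be a line bundle
on $Y_0$. Let $\Gamma\subset H^0(Y_0,L^p)$ be a subspace which maps onto
$L^p\otimes\sO_{Y_0}/\mathfrak m_y^4$ for every closed point $y$. Let $X_0\to Y_0$ be the cover obtained
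by taking the $p$-th root of a general element of $\Gamma$. Then $X_0$ is integral, and it has a
projective resolution $\tilde X_0\to X_0$ with the following properties.
\begin{enumerate}
\item
The pullback of $\omega_{Y_0}\otimes L^p$ is isomorphic to a subsheaf of $\Omega^{n-1}_{\tilde X_0}$.
\item
The morphism $\tilde X_0\to X_0$ is universally $\CH_0$-trivial.
\end{enumerate}
\end{thm}

Here (1) is due to Koll\'ar, and (2) to Colliot-Th\'el\`ene--Pirutka and Okada.

\begin{lemma}[{\cite[Lemma V.5.1]{Kol96}}]\label{notsep}
A smooth projective variety on which $\Omega^i$ contains a big line bundle for some $i>0$ is not
separably uniruled.
\end{lemma}

Choose general linear forms $\bar h_1,\dots,\bar h_c$ over $\Bbbk$. By Lemma \ref{geometry} (1) and
Bertini's theorem, they cut out a smooth $n$-dimensional variety $Y_0\subset B_\Bbbk$. Since
$pm>\iota-c\geq3$, Theorem \ref{forms} applies to $L=\sO(mH)$ and the space $\Gamma$ of restrictions
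of forms of degree $pm$. We fix a general such form $\bar g$, and let $\tilde X_0\to X_0\to Y_0$ be the
resulting varieties. As $\omega_{Y_0}\otimes L^p\simeq\sO(aH)$, we get an injection
\begin{equation}\label{injection}
\sO_{\tilde X_0}(aH)\hookrightarrow\Omega^{n-1}_{\tilde X_0}.
\end{equation}

The next lemma is the trace argument of Chen and Stapleton \cite{CS}.

\begin{lemma}\label{trace}
Let $\psi\colon\tilde X_0\dashrightarrow\pr^1\times T$ be a separable generically finite dominant rational
map of degree $d$. Then $2d>a+1$.
\end{lemma}

\begin{proof}
We may assume that $T$ is smooth. For a regular $(n-1)$-form $\alpha$ on $\tilde X_0$, the trace
$\Tr\alpha$ is regular on $\pr^1\times T$. Indeed, let $\psi'\colon X'\to\pr^1\times T$ be the
normalization in $\Bbbk(\tilde X_0)$. After removing a closed subset of codimension at least two from
$\pr^1\times T$, the variety $X'$ is smooth and $X'\dashrightarrow\tilde X_0$ is a morphism. For each local
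$1$-form $\beta$ on $\pr^1\times T$ we have $(\Tr\alpha)\wedge\beta=\Tr(\alpha\wedge\psi'^*\beta)$, and this
is regular by duality for finite morphisms. So $\Tr\alpha$ is regular in codimension one, hence everywhere.

Every regular form on $\pr^1\times T$ is pulled back from $T$. So if $\Tr\alpha$ vanishes at one point of
a line $\pr^1\times\{\tau\}$, then it vanishes at every point of that line.

Take two general points on a general such line. The map $\psi$ is finite \'etale over them. At their
$2d$ preimages the map \eqref{injection} is injective on fibers. These preimages have distinct images in
$Y_0$, because $X_0\to Y_0$ is bijective and $\tilde X_0\to X_0$ is birational. If $a\geq2d-1$, then a
suitable product of $a$ linear forms vanishes at all but one of them. The trace of the corresponding
$(n-1)$-form vanishes at exactly one of our two points, a contradiction.
\end{proof}

\subsection{Specialization}

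Specialization results of the following kind go back to Matsusaka; see \cite[Section IV.1]{Kol96} and
\cite{CS}. We deduce the versions we need from the ruled residue theorem.

\begin{thm}[{\cite{Ohm}}]\label{ohm}
Let $F$ be a field and consider a valuation on $F(t)$. If the residue field of $F(t)$ is not algebraic over
that of $F$, then it is a simple transcendental extension of a finite extension of the residue field of $F$.
\end{thm}

\begin{proposition}\label{birational}
Let $X$ be as in Notation \ref{X}.
\begin{enumerate}
\item
Every uniruling of $X$ has degree divisible by $p$.
\item
If $X$ has a generically finite dominant rational map of degree $d<p$ to a ruled variety, then $2d>a+1$.
\item
$X$ is not stably rational.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R$ be the ring of Witt vectors of $\Bbbk$ and let $K$ be an algebraic closure of its fraction field.
Each residue class in $R$ is uncountable. So we can lift $\bar h_1,\dots,\bar h_c,\bar g$ to forms over $R$
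whose coefficients are algebraically independent over $\Q$. The lifts define a flat projective $R$-scheme
$\sX$ with special fiber $X_0$. There is a field isomorphism $K\simeq\C$ which carries these coefficients to
those of $h_1,\dots,h_c,g$. We may therefore identify $X$ with $\sX_K$.

Let $R'$ be the normalization of $R$ in a finite extension of its fraction field. It is a discrete valuation
ring with residue field $\Bbbk$. Since $X_0$ is integral, the local ring of $\sX_{R'}$ at the generic point of
$X_0$ is a discrete valuation ring. The union of these local rings defines a valuation $\nu$ on $K(X)$ with
residue field $\Bbbk(X_0)$.

We use the following consequence of Theorem \ref{ohm}. Let $F$ be a function field of transcendence degree
$n-1$ over $K$. Consider a valuation on $F(t)$ which extends that of $K$, and whose residue field is a
function field of transcendence degree $n$ over $\Bbbk$. The residue field of $F$ has transcendence degree at
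most $n-1$ over $\Bbbk$. Hence the residue field of $F(t)$ is the function field of a ruled variety.

(1) Suppose that $K(X)\subset F(t)$ is a finite extension of degree prime to $p$. Its degree is the sum of the
degrees of the henselizations at the extensions of $\nu$. So one of these local degrees is prime to $p$. By
Ostrowski's lemma it is a multiple of the corresponding residue degree. The residue field of this extension is
thus finite and separable over $\Bbbk(X_0)$, and it is ruled by the previous paragraph. So $\tilde X_0$ is
separably uniruled. As $a\geq1$, this contradicts \eqref{injection} and Lemma \ref{notsep}.

(2) Suppose that $F(t)\subset K(X)$ has degree $d<p$. Then $\Bbbk(X_0)$ has some degree $d'\leq d$ over the
residue field of $\nu|_{F(t)}$, and the latter field is ruled. This extension is separable since $d'<p$.
Lemma \ref{trace} gives $2d\geq2d'>a+1$.

(3) Suppose that $X$ is stably rational. Then it is universally $\CH_0$-trivial. The specialization theorem
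\cite[Th\'eor\`emes 1.12 and 1.14]{CTP1} says that this property passes from the smooth geometric generic fiber
to a universally $\CH_0$-trivial resolution of an integral special fiber, when the residue field is algebraically
closed. By Theorem \ref{forms} (2), $\tilde X_0$ is then universally $\CH_0$-trivial. Such a smooth projective
variety has no nonzero regular forms of positive degree by \cite[Lemma 2.2]{Tot}. This contradicts
\eqref{injection}.
\end{proof}

\section{Examples and applications}

\subsection{A double cover}

\begin{corollary}[Counterexample to Conjecture \ref{conj}]\label{252}
Let $B$ be the variety of isotropic $21$-planes for an alternating form of rank $42$ on $\C^{43}$, and let
$X\to B$ be the double cover branched along a very general hypersurface section of degree $24$. Then $X$ is a
K-unstable Fano manifold with $\dim X=252$ and $\rho_X=1$. It is neither ruled nor stably rational, and it
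contains no cylinder.
\end{corollary}

\begin{proof}
This is the case $(k,b,c,p,m)=(21,1,0,2,12)$ of Notation \ref{X}. We have $\iota=23$, $n=252$, $r=11$ and
$a=1$. Proposition \ref{volume} gives
\[
r\,s(21,1)>\sqrt{11\pi/8}>2.
\]
Hence $\delta(X)<1$ by Proposition \ref{unstable}, and $X$ is K-unstable by Theorem \ref{valuative}. By
Proposition \ref{birational}, $X$ is not stably rational and has no uniruling of degree one. A variety containing
a cylinder is ruled, so $X$ contains none.
\end{proof}

\subsection{All large dimensions}

\begin{thm}\label{main}
Let $p$ be a prime and let $n\geq(6p)^8$. There is a Fano $n$-fold $X$ with $\rho_X=1$ which has the following
properties.
\begin{enumerate}
\item
We have $\delta(X)<6p\,n^{-1/8}$, and $X$ is not slope semistable along some smooth subvariety.
\item
Every uniruling of $X$ has degree divisible by $p$.
\item
Every generically finite dominant rational map from $X$ to a ruled variety has degree at least $p$.
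\item
$X$ is not stably rational.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\iota$ be the smallest positive integer with $\binom\iota2>n$, and put $u:=\binom\iota2-n$. Then
\[
1\leq u\leq\iota-1,\qquad \iota>\sqrt n\geq(6p)^4.
\]
Let $b\geq1$ be the largest integer with $\binom{2b}2\leq u$, and put $c:=u-\binom{2b}2$ and $k:=\iota-2b$.
We have $b^2\leq\binom{2b}2<\iota$ and $\binom{2b+2}2-\binom{2b}2=4b+1$. Hence
\[
b<\sqrt\iota,\qquad 0\leq c\leq4b<4\sqrt\iota\leq\iota/4,\qquad k>\iota/2.
\]
In particular $k\geq2$ and $c<k$.

Put $m:=\lceil(\iota-c)/p\rceil+2$. Then $a=pm-(\iota-c)$ satisfies $2p\leq a<3p$. Since $\iota\geq12p^2$, we get
\[
r=m-a>\frac{3\iota}{4p}-3p\geq\frac{\iota}{2p}.
\]
So Notation \ref{X} applies, and Proposition \ref{unstable} gives a Fano $n$-fold $X$ with $\rho_X=1$.
We have $b+1\leq2\sqrt\iota$ and $k+b\leq\iota$. By Proposition \ref{volume},
\[
\frac{2b}{r\,s(k,b)}\leq\frac{2\sqrt{(b+1)(k+b)}}{r}<4\sqrt2\,p\,\iota^{-1/4}<6p\,n^{-1/8}\leq1.
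\]
Thus (1) follows from Proposition \ref{unstable}. Assertions (2) and (4) are Proposition \ref{birational} (1) and
(3). If $d<p$, then $2d<2p\leq a$, so (3) follows from Proposition \ref{birational} (2).
\end{proof}

\begin{remark}
In the dimensions $n=k(k+3)/2$ one has $b=1$ and $c=0$. The destabilizing subvariety then has codimension two,
and the same proof gives $\delta(X)=O(p\,n^{-1/4})$. We do not claim that these exponents, or the dimension
$252$, are optimal. Since $s(k,b)<1$, the construction gives no information on Fano manifolds of index one.
\end{remark}

\subsection{Mori fiber spaces}

\begin{lemma}\label{bounded}
For each $f\in\Z_{>0}$ there is a constant $C(f)$ such that the total space of every Mori fiber space of relative
dimension at most $f$ has a uniruling of degree at most $C(f)$.
\end{lemma}

\begin{proof}
Let $P$ be the generic fiber, defined over the function field $F$ of the base, and let $q:=\dim P\leq f$. By the
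boundedness of terminal Fano varieties \cite{Bir}, there are $j$ and $d$, depending only on $f$, such that $-jK_P$
is very ample of degree at most $d$. We obtain an embedding $P\subset\pr_F^M$ with $M\leq d+f$, in which $P$ is cut
out set-theoretically by forms of degree $d$. By \cite{MM}, $P_{\bar F}$ is covered by rational curves of some
degree $e\leq2fj$.

Let $T\subset\pr_F^{(M+1)(e+1)-1}$ be the set of $(M+1)$-tuples of binary forms of degree $e$ which satisfy the
equations of $P$. It is cut out by forms of degree $d$. By B\'ezout's theorem, each of its irreducible components
has degree at most $d^{(M+1)(e+1)}$. For some component $T_1$, the general point of $T_1$ is a nonconstant map and
the evaluation map $\pr^1\times T_1\dashrightarrow P$ is dominant.

At a general geometric point, the differential of the evaluation map is surjective and is nonzero in the direction
of $\pr^1$. It remains surjective if we replace the tangent space of $T_1$ by a general subspace of dimension $q-1$.
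So a general linear section of $T_1$ of dimension $q-1$, defined over $F$, has a component $T_2$ such that
$\pr^1\times T_2\dashrightarrow P$ is dominant. This map is given by forms of bidegree $(e,1)$, so its degree is at
most $qe\deg T_2\leq fe\,d^{(M+1)(e+1)}$. The inclusion $F(P)\subset F(T_2)(t)$ is the required uniruling.
\end{proof}

\begin{corollary}\label{mori}
Let $f\in\Z_{>0}$ and $\varepsilon>0$. For every sufficiently large $n$, there is a Fano $n$-fold $X$ with
$\rho_X=1$ and $\delta(X)<\varepsilon$ which is not birational to any Mori fiber space of relative dimension at
most $f$.
\end{corollary}

\begin{proof}
Choose a prime $p>C(f)$. For $n\geq(6p/\min\{1,\varepsilon\})^8$, take $X$ as in Theorem \ref{main}. Then
$\delta(X)<\varepsilon$, and every uniruling of $X$ has degree greater than $C(f)$. The assertion follows from
Lemma \ref{bounded}.
\end{proof}

\end{document}
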